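\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\def\BN{\mathbb N}\def\BZ{\mathbb Z}\def\BQ{\mathbb Q}\def\BR{\mathbb R}\def\BC{\mathbb C}
\def\SL{\mathrm{SL}}\def\GL{\mathrm{GL}}\def\WRT{\mathrm{WRT}}
\def\Ext{\mathrm{Ext}}\def\Hom{\mathrm{Hom}}\def\den{\mathrm{den}}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\e{\mathbf e}\def\ii{\mathrm i}\def\bb{\mathsf b}
\def\tq{\tilde q}\def\ty{\tilde y}\def\Om{\Omega}\def\UHP{\mathfrak h}
\def\cD{\mathcal D}\def\cQ{\mathcal Q}\def\cV{\mathcal V}\def\cL{\mathcal L}
\def\cH{\mathcal H}\def\cF{\mathcal F}\def\cK{\mathcal K}

\title{Quantum Modularity for All Closed 3-Manifolds}
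\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Witten--Reshetikhin--Turaev invariant of every closed oriented three-manifold, multiplied by a finite $q$-Pochhammer symbol, is an entry of a matrix valued quantum modular form. Among closed hyperbolic manifolds this was known for one example. The same conclusion holds for the Kashaev invariant of every knot, for Nahm sums of every rank, and for the $\widehat Z$ series of all surgeries on the figure-eight knot with slope in $(-4,0)$. As a consequence, all Witten--Reshetikhin--Turaev and Kashaev invariants have asymptotic expansions to all orders, and their generating series continue analytically outside a finite set.
\end{abstract}

\section{Introduction}

This paper concerns the behaviour under $\SL_2(\BZ)$ of the $\mathfrak{sl}_2$ quantum invariants of an arbitrary closed three-manifold. The Witten--Reshetikhin--Turaev (WRT) invariant \cite{RT,Wi} is defined at roots of unity $q=\e(\tau)=\exp(2\pi\ii\tau)$, so it is a function of a rational number $\tau$. Lawrence and Zagier \cite{LZ,Za} found examples in which the failure of such a function to be modular is better behaved than the function itself. Garoufalidis--Zagier \cite{GZ1,GZ2} refined this observation. They expect a quantum invariant to be an entry of a matrix $\mathbf Z$ for which the quotient of $\mathbf Z(\gamma\tau)$ by $\mathbf Z(\tau)$ extends holomorphically to a cut plane. Wheeler \cite[Theorem 1.1]{W} proved this for the closed hyperbolic manifold $4_1(-1,2)$, the $-1/2$ surgery on the figure-eight knot. Our main result has no hypothesis on the manifold.

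\begin{Theorem}\label{thm:main}
Let $f\colon\BQ\to\BC$ be the WRT invariant of a closed oriented three-manifold, or the Kashaev invariant of a knot. Then, for some $m\ge0$, the function $(q;q)_mf$ is part of a matrix valued quantum modular form.
\end{Theorem}

The precise meaning is given in Definition~\ref{def:qmf}. The factor $(q;q)_m=(1-q)\cdots(1-q^m)$ plays the role of the normalising factor $1-q$ in \cite{LZ,W}. It vanishes at only finitely many roots of unity.

\subsection{Modularity conjectures}

The usual proof of such a statement writes down a state integral, factorises it by residues \cite{GK1,GK2}, and inverts one factor using an explicit quadratic relation. Cocycles are known for the three simplest hyperbolic knots \cite{AGL,GGMW,GZ1,GZ2}, the generalised $q$-hypergeometric equation \cite{GW}, the Brieskorn sphere $\Sigma(2,3,7)$ \cite{P2}, and one-dimensional state integrals \cite{GRW}. In the recent list of known cases in \cite[Section 1.1]{GRW}, the only closed hyperbolic manifold is $4_1(-1,2)$.

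Wheeler's theorem also covers the $q$-series $\widehat Z$ of that manifold. These series have not been defined for all three-manifolds. For surgeries on knots we use the definition of Gukov--Manolescu \cite{GM}.

\begin{Theorem}\label{thm:qser}
{\rm(a)} Let $\cK\subset\BZ^n$ be defined by finitely many rational linear inequalities and congruences. Let $l_0,\dots,l_e$ be integral affine forms with $l_1,\dots,l_e\ge0$ on $\cK$. Let $Q$ be a rational polynomial of degree at most two with $Q(k)\ge\delta|k|-C$ on $\cK$ for some $\delta>0$. Then, for some $m$, the product of $(q;q)_m$ and
\begin{equation}\label{eq:series}
\sum_{k\in\cK}(-1)^{l_0(k)}q^{Q(k)}\prod_{j=1}^e(q;q)_{l_j(k)}^{\epsilon_j},\qquad\epsilon_j=\pm1,
\end{equation}
is part of a matrix valued quantum modular form.

{\rm(b)} Let the knot $K$ be the closure of a homogeneous braid. There is $\varepsilon>0$ such that, for every surgery on $K$ with slope in $(-\varepsilon,0)$, the WRT invariant and all the $\widehat Z$ series, multiplied by some $(q;q)_m$, are part of one matrix valued quantum modular form. For $K=4_1$ one can take $\varepsilon=4$.
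\end{Theorem}

Part (a) includes all Nahm sums.

\subsection{Asymptotics of quantum invariants}

The conjectures of Witten \cite{Wi} and Chen--Yang \cite{CY} predict the asymptotics of the WRT invariant at $-1/\tau$ as $\tau\to\infty$ through integers and half-integers respectively. They are known for various families; see for example \cite{CM,MWYY,Oh,Sh,WY}. Wheeler \cite[Conjecture 1.7]{W} proposed one exact formula behind both, with coefficients periodic in $\tau$. Garoufalidis \cite{Ga} conjectured that the generating series of the invariants continues analytically outside a finite set. Quantum modularity gives a formula of the first kind, and the continuation, in every case.

\begin{Theorem}\label{thm:asymp}
Let $f$ be as in Theorem~{\rm\ref{thm:main}}.

{\rm(a)} There are finitely many functions $\chi_j\colon\BQ/\BZ\to\BC$, and functions $\omega_j$ holomorphic for large $\tau$ in a sector around $\BR_{>0}$, such that
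\[
f(-1/\tau)=\sum_j\omega_j(\tau)\chi_j(\tau)\qquad\text{for all large }\tau\in\BQ .
\]
Each $\omega_j$ has a non-zero asymptotic expansion
\[
\omega_j(\tau)\sim e^{Q_j(\tau)}\tau^{d_j}\sum_{l=0}^{l_j}(\log\tau)^l\sum_{k\ge0}a_{jlk}\tau^{-k/p},
\]
where $p\ge1$ is an integer and $Q_j$ is a polynomial of degree at most $p$ in $\tau^{1/p}$.

{\rm(b)} The series $\sum_{k\ge1}f(-1/k)z^k$ converges near $0$ and continues analytically along every path avoiding a certain finite subset of $\BC$.
\end{Theorem}

\subsection{The method and its limits}

We deform a $q$-hypergeometric sum by generic parameters, so that it satisfies a system of $q$-difference equations of finite rank. A Koszul complex computes the dual system, which replaces the quadratic relations. A regularised state integral then gives a map from solutions at $\tau$ to solutions at $-1/\tau$. We never factorise this integral: the transformation laws follow from the uniqueness of the solution of one inhomogeneous equation. Finally we specialise the parameters. The interpretation of quadratic relations as a duality is due to Garoufalidis--Wheeler \cite{GW}. The factors in the integrand that produce the inhomogeneous term follow \cite{GGMW,W}.

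Our results fall short of \cite[Conjecture 1.7]{W}. We do not prove Borel summability, exclude fractional powers from $Q_j$, or identify the exponents with Chern--Simons values. In particular, we do not prove the volume conjectures or Witten's conjecture. Our matrix depends on a presentation of the manifold and need not have minimal size. In Theorem~\ref{thm:qser}(b) the two invariants are put into one matrix by a direct sum. For $4_1(-1,2)$, the explicit $8\times8$ matrix of \cite{W} therefore contains more information.

\section{Matrix valued quantum modular forms}

In this section we fix the definition and reduce the construction of a matrix to that of a vector. Write $\BN=\{0,1,\dots\}$, $q^a=\e(a\tau)$ and $\tq=\e(-1/\tau)$. Let $S=[0,-1;1,0]$, $T=[1,1;0,1]$ and $U=[1,0;1,1]$. For $\gamma=[a,b;c,d]\in\SL_2(\BZ)$ put
\[
\BC_\gamma=(\BC\smallsetminus\BR)\cup\{\tau\in\BR\mid c\tau+d>0\},\qquad\BC'=\BC_S .
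\]
For $\tau\in\BQ\cap\BC_\gamma$ let $\lambda_\gamma(\tau)=c/(\den(\tau)\den(\gamma\tau))$. This is the additive cocycle of \cite{GZ2}.

\begin{Definition}\label{def:qmf}
A \emph{matrix valued quantum modular form} is a function $\mathbf Z\colon\UHP\cup\BQ\cup\overline\UHP\to\GL_\nu(\BC)$, holomorphic on the half planes, for which there are holomorphic maps $\Om_\gamma\colon\BC_\gamma\to\GL_\nu(\BC)$ with
\[
\mathbf Z(\gamma\tau)=\Om_\gamma(\tau)\,\mathbf Z(\tau)\,\mathbf j_\gamma(\tau)
\]
whenever both sides are defined. On each half plane $\mathbf j_\gamma$ is diagonal with entries $(c\tau+d)^{k_i}$, $k_i\in\BZ$. On $\BQ$ it is $\exp(\lambda_\gamma(\tau)V)$ for a constant matrix $V$. A function on $\BQ$ or $\UHP$ is \emph{part of} $\mathbf Z$ if it is the restriction of an entry in a column on which $\mathbf j$ acts trivially.
\end{Definition}

This is the definition in \cite[Section 4.4]{W}, with the automorphy factor restricted to a fixed shape.

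By a \emph{cocycle} we mean holomorphic maps $\Om_\gamma\colon\BC\smallsetminus\BR\to\GL_\nu(\BC)$ with $\Om_{\gamma\gamma'}(\tau)=\Om_\gamma(\gamma'\tau)\Om_{\gamma'}(\tau)$, such that $\Om_T=1$ and $\Om_S$ extends to a holomorphic map $\BC'\to\GL_\nu(\BC)$. Let $\mathbb X$ be $\BQ$ or $\UHP$. A \emph{modular vector} is a $1$-periodic function $\mathbf f\colon\mathbb X\to\BC^\nu$, holomorphic if $\mathbb X=\UHP$, with $\mathbf f(-1/\tau)=\Om_S(\tau)\mathbf f(\tau)$ on $\mathbb X\cap\BC'$ for some cocycle. The following lemma is standard; compare \cite{GW}.

\begin{Lemma}\label{lem:ext}
Each $\Om_\gamma$ extends to a holomorphic map $\BC_\gamma\to\GL_\nu(\BC)$, and $\mathbf f(\gamma\tau)=\Om_\gamma(\tau)\mathbf f(\tau)$ on $\mathbb X\cap\BC_\gamma$.
\end{Lemma}
\begin{proof}
The case $c=0$ is clear. If $c>0$, let $j=\lceil d/c\rceil$ and write $\gamma=\gamma'ST^j$. The bottom row of $\gamma'$ is $(jc-d,c)$, with $0\le jc-d<c$. For real $\tau\in\BC_\gamma$ we have $\tau+j>0$ and $ST^j\tau\in\BC_{\gamma'}$, so induction on $c$ applies. If $c<0$, use $\Om_\gamma(\tau)=\Om_{\gamma^{-1}}(\gamma\tau)^{-1}$.
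\end{proof}

Let $\cQ(\mathbb X)$ be the set of functions $f\colon\mathbb X\to\BC$ such that $(q;q)_mf=\rho\,\mathbf f$ for some $m$, some modular vector $\mathbf f$, and some row vector $\rho$ over $\BC[q^a:a\in\BQ]$. Direct sums and tensor products show that $\cQ(\mathbb X)$ is an algebra over this ring. It is stable under $\tau\mapsto\tau+1$ and under division by $1-q^j$, with arbitrary values where $q^j=1$. Since $\den(\gamma\tau)=(c\tau+d)\den(\tau)$ on $\BQ\cap\BC_\gamma$, we have $\den^{\pm1}\in\cQ(\BQ)$.

\begin{Proposition}\label{prop:matrix}
Any finite set of elements of $\cQ(\BQ)$ and $\cQ(\UHP)$, multiplied by some $(q;q)_m$, is part of one matrix valued quantum modular form.
\end{Proposition}
\begin{proof}
Take a direct sum and extend the vectors by zero. We get one cocycle $\Om$, one vector $\mathbf f$ on $\UHP\cup\BQ\cup\overline\UHP$, and a matrix $\rho$ of entire functions, such that the required functions are restrictions of entries of $\rho\,\mathbf f$.

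We construct a matrix $\mathbf Z_0$ with cocycle $\Om$. On $\UHP$ the cocycle defines a vector bundle on the modular orbifold, which extends over the cusp because $\Om_T=1$. Every vector bundle on the compactified orbifold is a direct sum of the line bundles of modular forms of integral weight \cite{Me}, \cite[Theorem 4.7]{CF}. Such a splitting is a matrix $\mathbf Z_0$ on $\UHP$ with diagonal automorphy factor. The lower half plane is treated by complex conjugation.

On $\BQ$, choose $V$ with $e^V=\Om_U(0)^{-1}$ and put $\mathbf Z_0(b/d)=\Om_\gamma(0)\exp(cV/d)$ for $d>0$. This is unchanged by $\gamma\mapsto\gamma U$, so it is well defined. It transforms correctly because $\lambda_\gamma(0)=c/d$. Finally take
\[
\mathbf Z=G\begin{pmatrix}1&0&0\\ \mathbf f&\mathbf Z_0&0\\0&0&1\end{pmatrix},\qquad G=\begin{pmatrix}1&0&0\\0&1&0\\0&\rho&1\end{pmatrix}.
\]
This satisfies Definition~\ref{def:qmf} with the maps $G(\gamma\tau)(1\oplus\Om_\gamma\oplus1)G(\tau)^{-1}$ and the automorphy factor $1\oplus\mathbf j\oplus1$.
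\end{proof}

\section{The $q$-holonomic module}

In this section we introduce a sum with generic parameters, from which all our invariants will be obtained. We show that its $q$-difference module has finite rank and compute the dual module.

\subsection{A universal sum}

Fix $1\le n\le N$ and a symmetric integer $N\times N$ matrix $B$ with $B_{jj'}=0$ for $j,j'>n$. Let $\beta$ be its diagonal and put $g(k)=(-1)^{\beta\cdot k}q^{(k\cdot Bk-\beta\cdot k)/2}$ for $k\in\BZ^N$. Regard $\BN^n$ as a subset of $\BZ^N$, and for $y=(y_1,\dots,y_N)$ consider
\[
H(y;q)=\sum_{k\in\BN^n}h_k,\qquad h_k=g(k)\,y^k\prod_{j>n}(y_j;q)_{(Bk)_j}.
\]
Here $(x;q)_{-l}=\prod_{i=1}^l(1-q^{-i}x)^{-1}$. Let $\sigma_i$ be the shift $y_i\mapsto qy_i$ and let $e_i$ be the standard basis of $\BZ^N$. Define operators
\[
X_i=\begin{cases}\sigma_i,&i\le n,\\(1-y_i)\sigma_i,&i>n,\end{cases}\qquad Y_i=(-1)^{B_{ii}}y_iX^{Be_i},\qquad\Delta=\prod_{i\le n}(1-Y_i).
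\]
The $X_i$ commute, the $Y_i$ commute, and $X_iY_j=q^{\delta_{ij}}Y_jX_i$. Moreover $Y^k=g(k)y^kX^{Bk}$, so $h_k=Y^k\cdot1$. Let $D$ be the $\BQ[q^{\pm1}]$-algebra generated by all $X_i^{\pm1},y_i^{\pm1}$. It is the tensor product of the algebras $D_i$ generated by $X_i^{\pm1},Y_i^{\pm1}$. Put
\[
P_i=(1-X_i)(1-Y_i)\quad(i\le n),\qquad P_i=1-X_i-Y_i\quad(i>n).
\]

We give $H$ a meaning in three situations.

(F) If $q\ne0$ is not a root of unity, $H$ is a formal power series in $y$.

(R) If $q$ is a root of unity of order $r$ and $i\le n$, then $Y_i^r$ is multiplication by $\eta_i(y_1^r,\dots,y_N^r)$, where $\eta_i(y)=(-1)^{B_{ii}}y_i\prod_{j>n}(1-y_j)^{B_{ij}}$. Hence $\Delta$ is bijective on meromorphic functions of $y\in(\BC^\times)^N$. We define
\begin{equation}\label{eq:root}
H=\Delta^{-1}1=\prod_{i\le n}\bigl(1-\eta_i(y_1^r,\dots,y_N^r)\bigr)^{-1}\sum_{0\le k_1,\dots,k_n<r}h_k .
\end{equation}

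(C) Call $B$ \emph{convergent} if $k\cdot Bk+\sum_{j>n}\min((Bk)_j,0)^2\ge0$ on $\BN^n$. In that case, for $0<|q|<1$, the identity $(x;q)_{-l}=(-x)^{-l}q^{l(l+1)/2}/(q/x;q)_l$ bounds $h_k\prod_{j>n}(q/y_j;q)_\infty$ by $C^{1+|k|}|y^k|$, locally uniformly. So $H$ is meromorphic for small $y_1,\dots,y_n$, with poles only where some $y_j$, $j>n$, lies in $q^\BZ$.

\begin{Lemma}\label{lem:ann}
In all three situations $\Delta H=1$ and $P_iH=0$. In situation {\rm(F)}, the $P_i$ generate the annihilator of $H$ in the specialisation of $D$ at $q$.
\end{Lemma}
\begin{proof}
The constant $1$ is killed by $1-X_i$ for $i\le n$ and by $P_i$ for $i>n$. These operators commute with $Y_{i'}$ for $i'\ne i$, which gives the first statement.

For the second, let $\Pi=\prod_{j>n}(y_j;q)_\infty$, where $1/(x;q)_\infty$ means the formal series $\sum_lx^l/(q;q)_l$. Then $X_i=\Pi\sigma_i\Pi^{-1}$ and
\[
H/\Pi=\sum_{k\in\BN^N}g(k)y^k\prod_{j>n}(q;q)_{k_j}^{-1}.
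\]
The linear map $y^k\mapsto g(k)y^k$ commutes with the $\sigma_i$ and intertwines $y_i$ with $\Pi^{-1}Y_i\Pi$. So we may assume $B=0$, and then it suffices to treat one variable.

Modulo the left ideal of $(1-\sigma)(1-y)$ we have $(1-q^my)\sigma^m\equiv1-y$. The quotient is therefore spanned by the $y^a$ and by the $\sigma^m$ with $m\ne0$. These send $1/(1-y)$ to linearly independent rational functions. Modulo the left ideal of $1-\sigma-y$, every element is $c(y)\sigma^{-m}$ for some large $m$ and some Laurent polynomial $c$. This kills $1/(y;q)_\infty$ only if $c=0$.
\end{proof}

\subsection{Finiteness}

For a finite set $\Lambda\subset\BZ^N\smallsetminus\{0\}$, let $\Sigma$ be the multiplicative set generated by the $1-q^jy^\ell$ with $j\in\BZ$, $\ell\in\Lambda$. The compactness argument in the next proof is that of Bieri--Strebel \cite{BS}.

\begin{Lemma}\label{lem:finite}
There are a finite set $\Lambda$ containing all $e_i$, and a number $\varrho$, with the following property. For every $a\in\BZ^N$ there are $p\in\Sigma$ and Laurent polynomials $c_m(y,q)$ such that
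\begin{equation}\label{eq:reduce}
X^ap\equiv\sum_{|m|\le\varrho}c_mX^m\pmod{\textstyle\sum_iDP_i}.
\end{equation}
\end{Lemma}
\begin{proof}
For $0\ne\chi\in\BR^N$ give $y^kX^m$ the weight $\chi\cdot m$, and let $P_i^\chi$ be the part of $P_i$ of highest weight. These parts depend only on the signs of finitely many rational linear forms in $\chi$. So there are finitely many non-zero integer vectors $\ell$ such that each $\chi$ has the same highest parts as one of them.

For such an $\ell$, put $Z_i=Y_i^{\ell_i}X_i^{-(B\ell)_i}$. Then $Z_i$ has $\ell$-weight zero, and $\prod_iZ_i$ equals $y^\ell$ up to a factor in $\pm q^\BZ$. If $X_i$ and $Y_i$ both have weight zero, then $Z_i=1$. Otherwise $P_i^\ell$ comes from a vertex or an edge of the Newton polygon of $P_i$, which is a unit square or triangle. It is then a unit, or a unit times $1\pm q^jM$ with $M$ a primitive monomial of weight zero. In the last case $Z_i$ is a power of $M$ up to a power of $q$. Thus, modulo $\sum DP_i^\ell$, each $Z_i$ is congruent to an element of $\pm q^\BZ$. Hence $\sum DP_i^\ell$ contains some $p=1-q^jy^{2\ell}$. Let $\Lambda$ consist of the vectors $2\ell$ and the $e_i$.

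Given $\chi$, write $p=\sum a_iP_i^\chi$ with each summand homogeneous of $\chi$-weight zero. Then $\sum a_iP_i$ gives a relation $p\equiv\sum c_mX^m$ in which every $m$ has $\chi\cdot m<0$. This condition is open in $\chi$. By compactness there are $\delta,C>0$ such that every unit vector $\chi$ admits such a relation with $\chi\cdot m\le-\delta$ and $|m|\le C$.

Let $|a|>\varrho:=C^2/2\delta$, take $\chi=a/|a|$, and multiply the relation on the left by $X^a$. All exponents on the right satisfy $|a+m|^2\le|a|^2-2\delta|a|+C^2<|a|^2$. As $\Sigma$ is stable under shifts, induction on $|a|^2$ finishes the proof.
\end{proof}

\subsection{Duality}

Fix this $\Lambda$ and put
\[
R=\Sigma^{-1}\BQ[y^{\pm1},q^{\pm1}],\qquad\cD=\Sigma^{-1}D=\bigoplus_{m\in\BZ^N}R\sigma^m,\qquad E=\cD\Big/\sum_i\cD P_i .
\]
By Lemma~\ref{lem:finite}, $E$ is finitely generated over $R$. The class of $\Delta$ in $E$ is killed by
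\[
P_i^0=1-X_i\quad(i\le n),\qquad P_i^0=P_i\quad(i>n).
\]
These generate the same left ideal as the $1-\sigma_i$, since for $j>n$ we have $P_j\equiv(1-y_j)(1-\sigma_j)$ modulo the first $n$ of them. So $1\mapsto\Delta$ is a $\cD$-linear map $R\to E$.

The dual $E^\vee=\Hom_R(E,R)$ is a $\cD$-module by $(\sigma^mf)(e)=\sigma^m(f(\sigma^{-m}e))$. Let $*$ be the anti-involution of $\cD$ that fixes $R$ and inverts each $\sigma_i$.

\begin{Proposition}\label{prop:dual}
The module $E$ is projective over $R$. There is $\theta\in E^\vee$ with $\theta(\Delta)=\prod_{j>n}(1-y_j)^{-1}$ such that $1\mapsto\theta$ is an isomorphism $\cD/\sum\cD P_i^*\to E^\vee$.
\end{Proposition}
\begin{proof}
Modulo any prime of $\BQ[q^{\pm1}]$, the ring $D_i$ is a domain and $P_i\ne0$. So right multiplication by $P_i$ on $D_i$ is injective, with cokernel flat over $\BQ[q^{\pm1}]$. Taking the tensor product and localising, the Koszul complex of $P_1,\dots,P_N$ is a free $\cD$-resolution of $E$. Therefore
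\[
\Ext^N_\cD(E,\cD)=\cD\Big/\sum P_i\cD,\qquad\Ext^{N+j}_\cD(E,\cD)=0\quad(j>0).
\]
There is also a spectral sequence $H^i(\BZ^N,\Ext^j_R(E,\cD))\Rightarrow\Ext^{i+j}_\cD(E,\cD)$. Since $E$ is finitely generated, $\Ext^j_R(E,\cD)=\bigoplus_m\Ext^j_R(E,R)\sigma^m$, and $\BZ^N$ permutes the summands freely. The group cohomology is thus concentrated in degree $N$, where it equals the coinvariants. We obtain
\[
\Ext^{N+j}_\cD(E,\cD)\cong\Ext^j_R(E,R),
\]
naturally in $E$. The right action of $\cD$ on the left side corresponds under $*$ to the left action on the right side. In particular $\Ext^j_R(E,R)=0$ for $j>0$, so $E$ is projective because $R$ is regular. The case $j=0$ gives $\theta$.

The same argument applies to $R=\cD/\sum\cD P_i^0$. The map $R\to E$ lifts to the Koszul complexes: on the summand indexed by $I\subset\{1,\dots,N\}$, multiply on the right by $\prod_{i\le n,\,i\notin I}(1-Y_i)$. This is the identity in top degree. By naturality, $\theta(\Delta)$ generates $R$ over $\cD$ and is killed by all $(P_i^0)^*$. These equations say that $\theta(\Delta)\prod_{j>n}(1-y_j)$ is shift invariant. It is therefore an invariant unit of $R$, that is, a unit of $\BQ[q^{\pm1}]$. Divide $\theta$ by it.
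\end{proof}

We view $E^\vee$ as a vector bundle $\cV$ over the locus where no element of $\Sigma$ vanishes. Its fibre $\cV_{(y,q)}$ consists of the linear forms on the fibre of $E$. There are transport maps
\[
A_m\colon\cV_{(y,q)}\to\cV_{(q^my,q)},\qquad(A_mv)(e)=v(\sigma^me).
\]
Fix finitely many $\epsilon_a\in E$ and $f_a\in E^\vee$ with $e=\sum f_a(e)\epsilon_a$ for all $e$. The \emph{entries} of a vector $v$ are the numbers $v(\epsilon_a)$. The entries of a map between fibres are those of the images of the $f_a$. Composition of maps is then multiplication of matrices.

In situations (R) and (C), the formula $F(P)=PH$ for $P\in\cD$ defines a meromorphic section $F$ of $\cV$ with
\begin{equation}\label{eq:F}
F(q^my)=A_mF(y),\qquad F(\Delta)=1 .
\end{equation}
In situation (C) the first equation continues $F$ meromorphically to all $y\in(\BC^\times)^N$ and $0<|q|<1$. Its poles lie where $y^\ell\in q^\BZ$ for some $\ell\in\Lambda$.

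\section{The state integral}

We now construct a function that solves the equations $P_i$ at $\tq$ and the dual equations $P_i^*$ at $q$. Let $u\in\BC^N$, $\tau\in\BC'$ and $\bb=\sqrt\tau$ with $\Re\bb>0$. Put $y=\e(u)$ and $\ty=\e(u/\tau)$.

The algebra $\cD$ has two commuting actions on meromorphic functions of $(u,\tau)$. In the first, $R$ acts through $(y,q)$ and $\sigma_i$ is $u\mapsto u+\tau e_i$. In the second, written $P\mapsto\tilde P$, the ring $R$ acts through $(\ty,\tq)$ and $\tilde\sigma_i$ is $u\mapsto u-e_i$.

Call a meromorphic function $f$ on $\BC^N\times\BC'$ \emph{moderate} if, for each $A>0$ and locally in $\tau$, there is $p\in\Sigma$ such that $p\tilde pf$ is holomorphic and $O(e^{C|u|})$ on the tube $|\Re(u/\bb)|\le A$. Moderate functions form a ring stable under both actions. Their poles lie on hypersurfaces $\ell\cdot u\in\BZ+\tau\BZ$ with $\ell\in\Lambda$, so they can be restricted to any value of $\tau$.

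\begin{Proposition}\label{prop:psi}
There is a moderate function $\psi$ with $\tilde P_i\psi=P_i^*\psi=0$ for all $i$ and $\tilde\Delta\psi=\prod_{j>n}(1-y_j)^{-1}$.
\end{Proposition}

The proof occupies the next two subsections.

\subsection{The integrand}

We use the following properties of Faddeev's quantum dilogarithm
\[
\Phi(z)=\frac{(q\e(z);q)_\infty}{(\e(z/\tau);\tq)_\infty};
\]
see \cite[Appendix A]{AK} and \cite{FKV}. It extends meromorphically to $\BC\times\BC'$, with poles at $\BN+\tau\BN$ and zeros at $-1-\tau-\BN-\tau\BN$. It satisfies
\[
\Phi(z-1)=(1-\e(z/\tau))\Phi(z),\qquad\Phi(z-\tau)=(1-\e(z))\Phi(z).
\]
In a strip $|\Re(z/\bb)|\le A$ it tends to $1$ at one end, and at the other it is asymptotic to a non-zero multiple of $\e(-z(z+1+\tau)/2\tau)$, locally uniformly in $\tau$. In particular $\Phi(u_j)^{\pm1}$ is moderate. Finally, let $\phi(z)=1/\Phi(-z-1-\tau)$ and $\mathcal C=-\frac12+\ii\bb\BR$. For $-\frac12\Re\bb<\Re(u/\bb)<0$ one has the Fourier transform
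\begin{equation}\label{eq:fourier}
\int_{\mathcal C}\phi(z)\e(uz/\tau)\,dz=\kappa(\tau)\Phi(u),
\end{equation}
where $\kappa$ is holomorphic and nowhere zero on $\BC'$.

Our integrand, on the contour $\mathcal C^N$, is
\[
I(z)=G(z)\prod_{i\le n}\frac1{\e(-z_i)-1}\prod_{j>n}\phi(z_j),\qquad G(z)=\e\Bigl(-\frac{z\cdot Bz+(\tau-1)\beta\cdot z}{2\tau}\Bigr).
\]
The quadratic exponents are purely imaginary along this contour, so $I$ grows at most exponentially. The state integral $\int I(z)\e(u\cdot z/\tau)\,dz$ and its shifts need not converge on a common domain. We therefore start from the Gaussian (FBI) transform
\[
\Psi(\xi)=\int_{\mathcal C^N}I(z)\,e^{-\pi(t-\xi)\cdot(t-\xi)}\,dz,\qquad z=\ii\bb t,\quad\xi\in\BC^N .
\]
Let $\ty_i$ and $y_i$ act on $\Psi$ by translating $I$, together with its contour, by $e_i$ and $\tau e_i$. Let $\tilde X_i$ and $X_i^*$ act by multiplying $I$ by $\e(-z_i/\tau)$ and $\e(-z_i)$. We claim that
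\begin{equation}\label{eq:Psi}
\tilde P_i\Psi=P_i^*\Psi=0 .
\end{equation}

The Gaussian factor satisfies
\[
G(z+e_i)=(-1)^{B_{ii}}\e(-(Bz)_i/\tau)G(z),\qquad G(z)=(-1)^{B_{ii}}\e(-(Bz)_i)G(z-\tau e_i).
\]
Hence $\tilde Y_i$ and $Y_i^*$ leave $G$ unchanged, and translate only the $i$-th one-variable factor and its contour. Contours may be moved across regions without poles, because of the Gaussian decay.

For $j>n$ we have $\phi(z-1)=(1-\e(-z/\tau))\phi(z)$ and $\phi(z-\tau)=(1-\e(-z))\phi(z)$. No pole is crossed when the contour is moved back, and \eqref{eq:Psi} follows. For $i\le n$, the operator $1-X_i^*$ turns the $i$-th factor into a constant, which $1-Y_i^*$ kills. By the residue theorem, $1-\tilde Y_i$ replaces the $i$-th factor and integration by evaluation at $z_i=0$, which $1-\tilde X_i$ kills. This proves \eqref{eq:Psi}.

Since $G=1$ when $z_1=\dots=z_n=0$, the same calculation shows that $\tilde\Delta\Psi$ is the transform of $\prod_{i\le n}\delta_0(z_i)\prod_{j>n}\phi(z_j)$.

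\subsection{Meromorphic continuation}

All functions below are holomorphic in $\tau$, and all bounds are locally uniform in $\tau$. For $A\in\BR$, let $\cH_A$ be the space of entire functions that satisfy, for some $C$,
\begin{equation}\label{eq:HA}
|\Theta(\xi)|\le C\exp\bigl(\pi|\Im\xi|^2+C|\Im\xi|+A|\Re\xi|\bigr).
\end{equation}
The function $\Psi$ lies in some $\cH_A$. The operators $y_i$ and $\ty_i$ are translations in $\xi$, so they preserve each $\cH_A$. Multiplication of $I$ by $e^{2\pi\alpha\cdot t}$ acts by
\[
(\mathsf M_\alpha\Theta)(\xi)=e^{2\pi\alpha\cdot\xi+\pi\alpha\cdot\alpha}\Theta(\xi+\alpha).
\]
Thus $\tilde X^a=\mathsf M_{a/\bb}$ and $(X^*)^a=\mathsf M_{a\bb}$.

By \eqref{eq:reduce} and \eqref{eq:Psi}, there is one constant $A_0$ such that for every $a$ some $p\in\Sigma$ has $\tilde X^a\tilde p\Psi\in\cH_{A_0}$. Hence $\tilde p\Psi$ satisfies \eqref{eq:HA} with its last term replaced by
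\[
A_0|\Re\xi|-2\pi\Re(1/\bb)\,a\cdot\Re\xi .
\]
This bound is also preserved by translations. Take $a=\pm Me_i$ with $M$ large and multiply the $2N$ resulting elements $p$. We conclude that for every $A>0$ there is $p\in\Sigma$ with $\tilde p\Psi\in\cH_{-A}$.

For $\Theta\in\cH_{-A}$ and $u=-\ii\bb v$, put
\[
(\cF\Theta)(u)=e^{\pi v\cdot v}\int_{\BR^N}\Theta(\xi)\e(v\cdot\xi)\,d\xi .
\]
This is holomorphic where $\Im v=\Re(u/\bb)$ has norm less than $A/2\pi$. Moving the contour to $\Im\xi=\Re v$ shows that it is $O(e^{C|u|})$ on smaller tubes. Moving contours also shows that $\cF$ turns $y_i$ and $\ty_i$ into multiplication by $\e(u_i)$ and $\e(u_i/\tau)$. Likewise it turns $\mathsf M_\alpha$ into $u\mapsto u-\bb\alpha$ when $A$ is large compared with $\alpha$.

It follows that the functions $\tilde p^{-1}\cF(\tilde p\Psi)$ agree on common tubes and define a moderate function $\psi_1$. It satisfies \eqref{eq:Psi}, with $\tilde X_i$ and $X_i^*$ read as the plain shifts $\tilde\sigma_i$ and $\sigma_i^{-1}$. By Fubini's theorem, $\cF$ applied to a Gaussian transform is the Fourier transform wherever the latter converges absolutely. So \eqref{eq:fourier} gives $\tilde\Delta\psi_1=\prod_{j>n}\kappa\Phi(u_j)$, with the same reading. Now put
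\[
\psi=\psi_1\Big/\prod_{j>n}\kappa\,\Phi(u_j-\tau).
\]
By the functional equations of $\Phi$, this division turns $\tilde\sigma_j$ into $(1-\ty_j)\tilde\sigma_j=\tilde X_j$, and $\sigma_j^{-1}$ into $\sigma_j^{-1}(1-y_j)=X_j^*$. Also $\Phi(u_j)/\Phi(u_j-\tau)=(1-y_j)^{-1}$. This proves Proposition~\ref{prop:psi}.\qed

\subsection{The connection matrix}

By Propositions~\ref{prop:dual} and~\ref{prop:psi}, the formula $\langle P,P'\theta\rangle=\tilde PP'\psi$, for $P,P'\in\cD$, is a well defined pairing of $E$ with $E^\vee$. It is linear for the second action of $\cD$ in its first argument, and for the first action in its second. It therefore defines a map with moderate entries
\[
\Om(u;\tau)\colon\cV_{(y,q)}\to\cV_{(\ty,\tq)},\qquad(\Om f)(e)=\langle e,f\rangle(u;\tau).
\]
For $m,m'\in\BZ^N$, linearity with respect to the shifts gives
\begin{equation}\label{eq:equiv}
\Om(u+m\tau-m';\tau)=A_{m'}\,\Om(u;\tau)\,A_m^{-1}.
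\end{equation}
Since $\tilde\Delta\psi=\theta(\Delta)$ and $\Delta$ is shift invariant in $E$, we also have
\begin{equation}\label{eq:norm}
(\Om f)(\Delta)=f(\Delta).
\end{equation}

\section{Quantum modularity}

In this section we show that $\Om$ generates a cocycle under which the section $F$ is modular. We then remove the parameters $y$.

\subsection{At rationals}

\begin{Proposition}\label{prop:rat}
For $\tau\in\BQ_{>0}$ we have $F(\ty;\tq)=\Om(u;\tau)F(y;q)$.
\end{Proposition}
\begin{proof}
Let $F'$ be the right side. By \eqref{eq:F} and \eqref{eq:equiv}, $F'(u+m\tau-m')=A_{m'}F'(u)$. So $F'$ is a meromorphic function of $\ty$, and $F'(P)=\tilde PF'(1)$ for $P\in\cD$. By \eqref{eq:norm}, $\tilde\Delta F'(1)=1$. Since $\Delta$ is injective at a root of unity, $F'(1)=H(\ty;\tq)$.
\end{proof}

\subsection{On the half planes}

Let $\SL_2(\BZ)$ act on $\BC^N\times(\BC\smallsetminus\BR)$ by $(u,\tau)\mapsto(u/(c\tau+d),\gamma\tau)$. Since $E$ is defined over $\BQ$, we can put
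\[
\Om_S=\Om,\qquad\Om_{S^{-1}}(u;\tau)=\overline{\Om(-\bar u;-\bar\tau)},\qquad\Om_{T^{\pm1}}=1 .
\]
Each maps the fibre of $\cV$ at $(u,\tau)$ to the fibre at its image. Composition defines $\Om_W$ for every word $W$ in $S^{\pm1},T^{\pm1}$. The transport maps identify the fibres over all points of $u+\BZ^N+\tau\BZ^N$. By \eqref{eq:equiv}, every $\Om_W$ respects these identifications.

Fix $\tau\notin\BR$ and a primitive $w\in\BZ^N$. For $\mu>0$ let $m(\tau)=\lfloor\mu|\Im\tau|^{-1/2}\rfloor w$. Let $\mathcal U$ be the set of $u$ with $\ell\cdot u\notin\BZ+\tau\BZ$ for all $\ell\in\Lambda$ orthogonal to $w$. This condition is invariant under $\SL_2(\BZ)$. A family of meromorphic functions of $u$, indexed by $\mu$, is \emph{tame} if on each compact subset of $\mathcal U$ it is holomorphic and $O(e^{C\mu})$ for large $\mu$.

In suitable monomial coordinates, $y\mapsto q^wy$ moves only the first coordinate. Let $Z_w$ be the divisor, at $0$ or $\infty$ in that coordinate, towards which it moves.

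\begin{Lemma}\label{lem:tame}
{\rm(a)} If the word $W$ has value $\gamma$, then the entries of $A_{m(\gamma\tau)}\Om_W(u;\tau)A_{m(\tau)}^{-1}$ are tame.

{\rm(b)} If $f$ is meromorphic on $(\BC^\times)^N$ and $f(q^{m(\tau)}y)$ is tame, then $f$ extends meromorphically across $Z_w$.
\end{Lemma}
\begin{proof}
(a) These maps compose, and they are the identity for $T^{\pm1}$. By conjugation it suffices to treat $W=S$. By \eqref{eq:equiv} the map is then $\Om(u+m(\tau)\tau-m(S\tau);\tau)$. We have $m(S\tau)=|\tau|m(\tau)+O(1)$ and $\Re\bb=|\tau|\Re(1/\bb)$. So the argument stays in a fixed tube, on which the entries are holomorphic and $O(e^{C\mu})$ after multiplication by some $p\tilde p$. A factor of $p\tilde p$ with $\ell\cdot w\ne0$ is bounded away from zero for large $\mu$. A factor with $\ell\cdot w=0$ is independent of $\mu$ and has no zero on $\mathcal U$.

(b) The image of $\mathcal U$ in the torus is the product of $\BC^\times$ with the complement of an analytic hypersurface. Apply tameness to an annulus times a small ball. We see that $f$ is holomorphic and of polynomial growth near $Z_w$, away from an analytic set of codimension two. Riemann's and Levi's extension theorems now apply.
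\end{proof}

\begin{Proposition}\label{prop:cocycle}
The map $\Om_W$ depends only on the value of $W$ in $\SL_2(\BZ)$.
\end{Proposition}
\begin{proof}
It suffices to show that $\Om_W=1$ when $W$ has value $1$. For fixed $\tau\notin\BR$, this is an endomorphism of $\cV$ depending only on $y$, and $\Om_W(q^my)=A_m\Om_W(y)A_m^{-1}$. By Lemma~\ref{lem:tame} with $w=\pm e_i$, its entries are meromorphic on $(\mathbb P^1)^N$ outside a set of codimension two. They are therefore rational.

The transpose of $\Om_W$ is thus a $\cD$-linear endomorphism $\alpha$ of $E\otimes_R\BC(y)$, where $q$ is specialised. By \eqref{eq:norm} it fixes $\Delta$, so $\Delta(\alpha(1)-1)=0$. By Lemma~\ref{lem:ann}, the map $P\mapsto PH$ embeds $E\otimes_R\BC(y)$ in the fraction field of $\BC[[y]]$. There $\Delta$ is injective, since each $Y_i$ raises the order at $y=0$. Hence $\alpha(1)=1$ and $\alpha=1$.
\end{proof}

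\begin{Proposition}\label{prop:uhp}
If $B$ is convergent and $\tau\in\UHP$, then $F(\ty;\tq)=\Om(u;\tau)F(y;q)$.
\end{Proposition}
\begin{proof}
Let $F'$ be the right side. As in Proposition~\ref{prop:rat}, it is a function of $\ty$, it is determined by $F'(1)$, and $\tilde\Delta F'(1)=1$. Take $w=e_1+\dots+e_n$. By convergence, the entries of $F(q^{m(\tau)}y)$ are tame. So are those of
\[
F'(\tq^{m(S\tau)}\ty)=\bigl(A_{m(S\tau)}\Om A_{m(\tau)}^{-1}\bigr)F(q^{m(\tau)}y).
\]
Thus $F'(1)$, like $H(\ty;\tq)$, is meromorphic along $Z_w$. For $i\le n$ the operator $\tilde Y_i$ raises the order along $Z_w$, so $\tilde\Delta$ is injective on such functions. Hence $F'(1)=H(\ty;\tq)$.
\end{proof}

\subsection{Specialising the parameters}

The point $u=0$ lies on polar hypersurfaces of $\Om$, so we approach it along a line. Call $w\in\BZ^N$ \emph{generic} if $\ell\cdot w\ne0$ for all $\ell\in\Lambda$ and the numbers $|w_i|$ are distinct. The polynomials $1-t^{|w_j|}$ are then multiplicatively independent modulo monomials, so no $\eta_i(t^w)$ is identically $1$.

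\begin{Theorem}\label{thm:special}
Let $w$ be generic and $m\in\BZ^N$. Every Laurent coefficient of $H(q^m\e(sw);q)$ at $s=0$ lies in $\cQ(\BQ)$. If $B$ is convergent, the same holds for $\cQ(\UHP)$.
\end{Theorem}
\begin{proof}
Put $u=sw$, $t=\e(s)$ and $\tilde t=\e(s/\tau)$. Let $h>0$ be a common multiple of the numbers $\ell\cdot w$. The substitution $y=t^w$ maps $R$ to the localisation $R_1$ of $\mathcal O=\BC[t^{\pm1},q^{\pm1}]$ at all $t^h-q^j$. Call a component of the curve $t^h=q^j$ \emph{resonant of slope} $j/h$. Only finitely many resonant curves have slope in a bounded interval. The transport $A=A_w$ covers $t\mapsto qt$, which raises slopes by one.

\emph{Step 1: a good basis.} Let $\cL^0$ be a finitely generated $\mathcal O$-submodule that generates $E^\vee\otimes_RR_1$. For an irreducible curve $\Gamma$, let $\cL^0_\Gamma$ be its localisation at $\Gamma$. Transport identifies $\cL^0_\Gamma$ with $\cL^0_{q\Gamma}$, except for finitely many resonant $\Gamma$.

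For non-resonant $\Gamma$ put $\cL_\Gamma=\cL^0_\Gamma$. For resonant $\Gamma$ let $\cL_\Gamma$ be the transport of $\cL^0_{q^j\Gamma}$, where $j\gg0$ if the slope is non-negative and $j\ll0$ if it is negative. This changes finitely many localisations. Hence $\cL=\bigcap_\Gamma\cL_\Gamma$ is a finitely generated reflexive module with these localisations \cite[Chapter VII, \S4]{Bo}, and it generates $E^\vee\otimes_RR_1$. As $\mathcal O$ is regular of dimension two, $\cL$ is projective, and so it is free \cite{Sw}.

In a basis of $\cL$, of size $\nu$ say, $A^{\pm1}$ has poles only on resonant curves with slope in $[-1,0)$.

\emph{Step 2: holomorphy.} In this basis $\Om(s;\tau)$ is a meromorphic matrix on $\BC\times\BC'$. So is its inverse, which equals $\Om_{S^{-1}}(s/\tau;-1/\tau)$ by Proposition~\ref{prop:cocycle}. The poles of both lie on the lines
\[
L_{a,b}\colon\ s=a\tau-b,\qquad a,b\in\tfrac1h\BZ .
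\]
On $L_{a,b}$ the point $(t,q)$ lies on a resonant curve of slope $a$, and $(\tilde t,\tq)$ on one of slope $b$. By \eqref{eq:equiv},
\[
\Om(s+\tau-1;\tau)=A(\tilde t,\tq)\,\Om(s;\tau)\,A(t,q)^{-1}.
\]
Suppose $\Om$ has a pole along $L_{a,b}$ with $a,b\ge0$. By Step 1 it then has a pole along $L_{a+j,b+j}$ for every $j\ge0$. These infinitely many lines all pass through $(s,\tau)=(a-b,1)$, which is impossible for a meromorphic function. Taking $j\le0$ excludes $a,b<0$ in the same way. The same argument applies to $\Om^{-1}$.

If $L_{a,b}$ meets $\{0\}\times\BC'$, then $a$ and $b$ are both zero, both positive or both negative. Hence $\Om$ is holomorphic and invertible near $\{0\}\times\BC'$.

\emph{Step 3: bounded pole order.} Each coordinate of $F$ is a fixed $R_1$-linear combination of finitely many functions $H(q^at^w;q)$. Let $q$ be a root of unity of order $r$. The Pochhammer symbols in \eqref{eq:root} have length $O(r)$, so boundedly many of their factors vanish at $t=1$, and each does so simply. The order of $1-\eta_i(t^{rw})$ at $t=1$ is independent of $r$. Each $t^h-q^j$ vanishes there at most simply. So the order of the pole of $F$ at $s=0$ is bounded independently of $q$.

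In the convergent case, $F$ is meromorphic on $\BC\times\UHP$ with poles on the lines $L_{a,b}$. Only $L_{0,0}$ meets $\{0\}\times\UHP$. So the pole order is again bounded, and the Laurent coefficients are holomorphic.

\emph{Step 4: jets.} For large $e$ let $J=s^{-e}\BC[[s]]^\nu/s^e\BC[[s]]^\nu$. Define $\Om^J_\gamma(\tau)\in\GL(J)$ by $v\mapsto v'$, where
\[
v'\bigl(s/(c\tau+d)\bigr)=\Om_\gamma(s;\tau)v(s).
\]
By Step 2 and Proposition~\ref{prop:cocycle} this is a cocycle. By Step 3 and Propositions~\ref{prop:rat} and~\ref{prop:uhp}, the class $\mathbf f$ of $F$ in $J$ is a modular vector.

Finally, $H(q^mt^w;q)=\rho(t,q)F$ for a row vector $\rho$ over $R_1$. For some $j_0$, the Laurent coefficients of $\rho$ in $s$ lie in $\BC[q^{\pm1},(q;q)_{j_0}^{-1}]$, and this expansion is valid whenever $(q;q)_{j_0}\ne0$. For $e$ large, a given coefficient of $H$ is therefore a combination of entries of $\mathbf f$ over this ring. Multiplying by a sufficiently long $(q;q)_{j}$ clears the denominators and makes both sides vanish at the excluded roots of unity.
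\end{proof}

\section{The quantum invariants}

It remains to express the invariants through the Laurent coefficients of Theorem~\ref{thm:special}.

\subsection{The WRT invariant}

In this subsection $\tau\in\BQ$ and $r=\den(\tau)$.

\begin{Proposition}\label{prop:finite}
Let $Q$ be a rational polynomial of degree at most two, let $a,\epsilon\in\BZ^n$, and let $l_1,\dots,l_e$ be integral affine forms in $(k,r)$. Then
\[
\sum_{\substack{0\le k_1,\dots,k_n<r\\ l_1(k,r)=\dots=l_e(k,r)=0}}(-1)^{a\cdot k}q^{Q(k)}\prod_i(q;q)_{k_i}^{\epsilon_i}\ \in\ \cQ(\BQ).
\]
\end{Proposition}
\begin{proof}
First suppose that there are no equations, that $a=0$, and that $Q$ has integer coefficients and no constant term. We have
\[
(q;q)_k=(x;q)_k\big|_{x=q},\qquad(q;q)_k^{-1}=(-1)^kq^{-k(k+1)/2}(x;q)_{-k}\big|_{x=1}.
\]
So our sum is the value at some $y=q^m$ of the finite sum $H_0=\sum h_k$ in \eqref{eq:root}, for a suitable $B$. Since $k_i<r$, the function $H_0$ is holomorphic at that point.

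The Laurent coefficients of $1-\eta_i(\e(rsw))$ are constant multiples of powers of $r$. Hence, by Theorem~\ref{thm:special}, the coefficient of $s^j$ in $H_0(q^m\e(sw))$ lies in $\cQ(\BQ)$ for generic $w$. It is a homogeneous polynomial of degree $j$ in $w$, so by interpolation all its coefficients lie in $\cQ(\BQ)$. Thus the claim holds in this case, even with an arbitrary polynomial in $k$ inserted in the summand.

Next let $l$ be one of the affine forms. We have $|l|\le Cr$ on the range of summation. The indicator function of $l=0$ is therefore
\[
\frac1r\sum_{0\le k_0<r}q^{k_0\,l(k,0)}\prod_{0<|j|\le C}\Bigl(1-\frac{l(k,r)}{jr}\Bigr).
\]
Each equation can thus be traded for a new variable and a polynomial in $k$ and $1/r$.

Finally, split the sum according to the residue $k''$ of $k$ modulo a sufficiently divisible integer $M$, and add variables $k'$ with $k=Mk'+k''$. On each piece the sign is constant, and $Q(k)-Q(k'')$ is a polynomial in $k'$ with integer coefficients.
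\end{proof}

We recall the definition of the invariant \cite{BCL,KM,RT}. For a framed link $L$, let $J_L(\lambda)$ be the coloured Jones polynomial for the highest weights $\lambda=(\lambda_1,\lambda_2,\dots)$. Put
\[
Z_L=\sum_{0\le\lambda_a\le r-2}J_L(\lambda)\prod_a[\lambda_a+1],\qquad[\lambda+1]=\sum_{i=0}^\lambda q^{\lambda/2-i}.
\]
Let $M$ be the result of surgery on $L$, let $b_\pm$ be the numbers of positive and negative eigenvalues of the linking matrix, and let $Z_\pm$ be $Z_L$ for the unknot with framing $\pm1$. For $r\ge2$,
\begin{equation}\label{eq:wrt}
\WRT(M;\tau)=Z_L\,Z_+^{-b_+}Z_-^{-b_-}.
\end{equation}
This is undefined when the numerator of $\tau$ is $2$ modulo $4$, and we then set it equal to $0$. The value for $r=1$ plays no role.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $v_0,\dots,v_\lambda$ be the basis of the representation of highest weight $\lambda$ in which the lowering operator sends $v_i$ to $v_{i+1}$. On the tensor product for the weights $\lambda,\mu$, the $R$-matrix and its inverse act by
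\[
v_i\otimes v_j\mapsto\sum_{k=0}^{\min(i,\mu-j)}(\mp1)^kq^{Q_\pm}\frac{(q;q)_i\,(q;q)_{\lambda-i+k}}{(q;q)_k\,(q;q)_{i-k}\,(q;q)_{\lambda-i}}\,v_{i-k}\otimes v_{j+k},
\]
where
\begin{align*}
Q_+&=\tfrac12k(k-1-\lambda)+\tfrac14(\lambda-2i+2k)(\mu-2j-2k),\\
Q_-&=-\tfrac12k\lambda-\tfrac14(\lambda-2i)(\mu-2j).
\end{align*}
Present $L$ as a closed braid. Then $J_L$ is a sum of products of these coefficients, of factors $q^{\lambda/2-i}$ from the quantum trace, and of framing factors $q^{\pm\lambda(\lambda+2)/4}$. Give each label and each Pochhammer index its own variable, and express the inequalities by slack variables. All of these lie in $[0,r)$, so $Z_L\in\cQ(\BQ)$ by Proposition~\ref{prop:finite}.

By \cite{MM}, the Kashaev invariant is the same state sum with $\lambda=r-1$, zero framing and one strand cut open. It too lies in $\cQ(\BQ)$.

We must still invert $Z_\pm$. Completing the square gives
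\[
Z_+=\overline{Z_-}=\frac{q^{-1/4}}{1-q}\,\mathcal G,\qquad\mathcal G=\sum_{k\bmod2r}q^{k^2/4}.
\]
Let $\zeta=(1-q)(1-q^{-1})Z_+Z_-/r\in\cQ(\BQ)$. For $r\ge2$ it equals $|\mathcal G|^2/r$. This is $2$, $4$ or $0$ according as the numerator of $\tau$ is odd, $0$ modulo $4$ or $2$ modulo $4$. Hence
\[
(1-q)(1-q^{-1})Z_\mp\,(6-\zeta)/8r\ \in\ \cQ(\BQ)
\]
equals $1/Z_\pm$ where $Z_\pm\ne0$ and vanishes elsewhere. After adding an unknot we may assume $b_+\ge1$, and then \eqref{eq:wrt} lies in $\cQ(\BQ)$. Proposition~\ref{prop:matrix} completes the proof.
\end{proof}

For an integer homology sphere one may prefer, as in \cite{W}, Habiro's function $J_M(q)$ on all roots of unity \cite{Ha}. It equals \eqref{eq:wrt} when the numerator of $\tau$ is odd, a condition with indicator function $\iota=\zeta(4-\zeta)/4$. Put $\iota'(\tau)=\sum_{j=0}^3\iota(\tau+j)\in\{2,4\}$. For $r\ge2$ we get
\[
J_M(q)=\frac{6-\iota'(\tau)}8\sum_{j=0}^3\iota(\tau+j)\WRT(M;\tau+j).
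\]
So $J_M\in\cQ(\BQ)$, and all our theorems hold for it too.

\subsection{The $\widehat Z$ series}

\begin{proof}[Proof of Theorem~\ref{thm:qser}]
By Proposition~\ref{prop:matrix} it suffices to show that the series lie in $\cQ(\UHP)$.

(a) The set $\cK$ is a finite disjoint union of translates of free submonoids of $\BZ^n$ \cite{ES}. So we may assume $\cK=\BN^n$; the case $n=0$ is trivial. Write $l_j=d_j+l_j'$ with $l_j'$ linear. Then $d_j$ and the coefficients of $l_j'$ are non-negative. After splitting into residue classes, we may assume that the sign is constant, that $Q-Q(0)$ has integer coefficients, and that the $l_j'$ have even coefficients. Now use
\[
(q;q)_{d+l}=(q;q)_d\,(q^{d+1};q)_l,\qquad\frac1{(q;q)_{d+l}}=\frac{(-1)^lq^{-dl-l(l+1)/2}}{(q;q)_d}\,(q^{-d};q)_{-l}.
\]
The series becomes $\pm q^{Q(0)}\prod_j(q;q)_{d_j}^{\epsilon_j}\,H(q^m;q)$ for suitable $B$ and $m$. The expression in condition (C) is twice the quadratic part of $Q$, so $B$ is convergent.

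Since $Q(k)\ge\delta|k|-C$, the series $H$ converges normally near the set where $|y_i|\le|q|^{m_i}$ for $i\le n$ and $y_j=q^{m_j}$ for $j>n$. It therefore agrees near $q^m$ with its meromorphic continuation. Its value there is the constant term in Theorem~\ref{thm:special}.

(b) For the slope $-a/b<0$, each $\widehat Z$ series is obtained from the two-variable series $F_K(x;q)$ as follows, up to a sign and a rational power of $q$ \cite{GM}. Multiply by $x^{1/2b}-x^{-1/2b}$, keep the terms $x^u$ with $bu$ in a given class modulo $a$, and replace $x^u$ by $q^{bu^2/a}$.

For the figure-eight knot, $F_K$ is the antisymmetrisation under $x\mapsto1/x$ of
\[
x^{1/2}(1-x)\sum_{k,j,l\ge0}x^{k+j+l}q^{-kl}\binom{k+j}{j}_q\binom{k+l}{l}_q ;
\]
see \cite[Section 2.3]{W}. Since $kl\le(k+j+l)^2/4$, the surgery formula gives a finite combination of series \eqref{eq:series} whenever $a/b<4$.

For the closure of a homogeneous braid, $F_K$ is given by Park's inverted state sum \cite[Theorem 1]{P1}. Its terms are products of $q$-binomial coefficients, powers of $q$ with quadratic exponent, powers of $x$ with affine exponent, and Pochhammer symbols in $x^{-1}$ or their inverses. Expand the last by the $q$-binomial theorem. We obtain finitely many sums of the shape \eqref{eq:series} with an extra factor $x^{-l(k)}$, where $l$ is affine. By the degree bounds of \cite[Section 2]{P1}, only finitely many terms have $l(k)$ below any given bound. On each free monoid this forces $l(k)\ge\delta|k|-C$. The exponent of $q$ after surgery therefore grows quadratically once $b/a$ is large, and (a) applies.
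\end{proof}

\section{Asymptotics}

The cocycle of a parabolic element is holomorphic at its fixed point. This gives a linear difference equation in the level with coefficients analytic at infinity. A similar mechanism underlies the expansions of period functions found by Lewis--Zagier \cite{LeZ}.

\begin{proof}[Proof of Theorem~\ref{thm:asymp}]
We only use that $f\in\cQ(\BQ)$. Let $\mathbf f$ be a corresponding modular vector. Put $\mathbf g(\tau)=\mathbf f(-1/\tau)$ and $\mathsf A(\tau)=\Om_{U^{-1}}(-1/\tau)$. By Lemma~\ref{lem:ext}, $\mathsf A$ is holomorphic and invertible at $\infty$. For large rational $\tau$,
\begin{equation}\label{eq:level}
\mathbf g(\tau+1)=\mathsf A(\tau)\mathbf g(\tau),\qquad f(-1/\tau)=\rho(\tau)\mathbf g(\tau),
\end{equation}
where the row vector $\rho$ is meromorphic at $\infty$.

(a) The map $\rho'(\tau)\mapsto\rho'(\tau+1)\mathsf A(\tau)$ is a bijection on row vectors holomorphic at $\infty$. It is also a bijection on the span of the iterates of $\rho$ over the meromorphic germs. Replace $\mathbf g$ by its pairings with a basis of the intersection of these two modules. We may then assume in \eqref{eq:level} that the iterates of $\rho$ span all row vectors.

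We use the classical theorem on difference equations whose matrix is holomorphic and invertible at infinity \cite{BF}, \cite[Chapters 7 and 9]{PS}. It gives an invertible matrix solution
\[
\mathsf Y(\tau)=\mathsf Y_0(\tau)\,\tau^{\mathsf L}e^{\mathsf Q(\tau)},
\]
holomorphic for large $\tau$ in a sector around $\BR_{>0}$. Here $\mathsf L$ is constant and in Jordan form. The matrix $\mathsf Q$ is diagonal, commutes with $\mathsf L$, and has entries of degree at most $p$ in $\tau^{1/p}$. The matrix $\mathsf Y_0$ has an invertible asymptotic expansion over $\BC((\tau^{-1/p}))$.

The vector $(\chi_j)=\mathsf Y^{-1}\mathbf g$ is periodic, and $(\omega_j)=\rho\mathsf Y$ has expansions of the required form. If the expansion of some $\omega_j$ vanished, then all iterates of $\rho$ would kill the $j$-th column of the formal solution. This is impossible.

(b) By \eqref{eq:level}, $\mathbf g(k)$ grows at most exponentially. Put $\mathbf G(\zeta)=\sum_{k\ge k_0}\mathbf g(k)e^{-k\zeta}$, and fix $\zeta_0$ with large real part. If $a(\tau)=\sum_{j\ge1}a_j\tau^{-j}$ converges near $\infty$, then $\hat a(\xi)=\sum a_j\xi^{j-1}/(j-1)!$ is entire of exponential type. For $k_0$ larger than this type,
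\begin{equation}\label{eq:volterra}
\sum_{k\ge k_0}a(k)\mathbf g(k)e^{-k\zeta}=\int_\zeta^{\zeta_0}\hat a(\xi-\zeta)\mathbf G(\xi)\,d\xi+\int_{\zeta_0}^{+\infty}\hat a(\xi-\zeta)\mathbf G(\xi)\,d\xi,
\end{equation}
and the last integral is entire in $\zeta$. Taking $a=\mathsf A-\mathsf A(\infty)$ turns \eqref{eq:level} into the Volterra equation
\[
\bigl(e^\zeta-\mathsf A(\infty)\bigr)\mathbf G(\zeta)=\int_\zeta^{\zeta_0}\hat a(\xi-\zeta)\mathbf G(\xi)\,d\xi+(\text{an entire function}).
\]
Picard iteration continues $\mathbf G$ along every path on which $e^\zeta$ avoids the eigenvalues of $\mathsf A(\infty)$. Multiplying the coefficients by $\rho(k)$ amounts to differentiations and to \eqref{eq:volterra}, and both preserve this continuation. Now put $z=e^{-\zeta}$.
\end{proof}

\end{document}
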